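\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=480pt,textheight=650pt,centering]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Zd}{\mathbb Z^d}
\newcommand{\MM}{\mathbb M}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Cl}{\mathcal C}
\newcommand{\gh}{\mathfrak g}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\nlra}{\nleftrightarrow}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf 1}

\title{Near-critical Ornstein--Zernike decay\\ for the Ising model in three and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove matching upper and lower bounds on the two-point function of the nearest-neighbour Ising model on $\Zd$, for every $d\ge3$, uniformly in the position and as the temperature decreases to its critical value. The bounds describe the passage from critical to Ornstein--Zernike decay. They need no small parameter and include $d=3$ and $d=4$. It follows that every correlation length of finite order is comparable to the true correlation length, that the one-particle pole carries a positive fraction of the susceptibility, and that the critical two-point function is doubling at every scale. The main step is an inequality of Simon--Lieb type which loses only a constant factor at each scale up to the correlation length. We obtain it by comparing a random current on the lattice with a random current on an arbitrary subgraph.
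\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Two regimes of decay}

Let $G(x)=\langle\sigma_0\sigma_x\rangle$ be the two-point function of the nearest-neighbour Ising model on $\Zd$ at inverse temperature $\beta\le\beta_c$, and let $\chi=\sum_xG(x)$. For $\beta<\beta_c$ there are a \emph{mass} $m>0$ \cite{ABF87} and a norm $|\cdot|_\beta$, with $\|x\|_\infty\le|x|_\beta\le\|x\|_1$, such that $-n^{-1}\log G(nx)\to m|x|_\beta$. The \emph{correlation length} $\xi=1/m$ diverges as $\beta\uparrow\beta_c$.

For each fixed $\beta<\beta_c$, Campanino, Ioffe and Velenik \cite{CIV03} proved Ornstein--Zernike (OZ) decay: the exponential $e^{-m|x|_\beta}$ comes with a prefactor of order $|x|^{-(d-1)/2}$. Their argument controls neither the size of this prefactor nor the onset of this behaviour as $\beta\uparrow\beta_c$. Below the correlation length one expects instead a critical power $|x|^{-(d-2+\eta)}$. Liu and Slade \cite[(1.8)]{LS26} conjectured that the two regimes combine as
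\begin{equation}\label{conj}
G(x)\asymp\frac{\max\{1,m|x|\}^{\eta+(d-3)/2}}{|x|^{d-2+\eta}}\,e^{-m|x|_\beta}.
\end{equation}
They proved this with $\eta=0$, together with exact asymptotics, for random walks and for high-dimensional self-avoiding walk and percolation. For the last two models they use the lace expansion. For planar random-cluster models, D'Alimonte and Manolescu \cite{DM25} proved a version in which a one-arm probability replaces the critical power. They use Russo--Seymour--Welsh theory.

Neither tool is available in three dimensions. The basic difficulty is to exclude a light particle that is very weakly coupled to the spin. Such a particle would determine $\xi$ while contributing almost nothing to $\chi$, and reflection positivity of $G$ does not rule it out. We exclude it in every dimension $d\ge3$.

\smallskip\noindent\textbf{Notation.}
We write $|x|=\|x\|_\infty$. For real $r>0$, let $B_r(u)=\{y\in\Zd:|y-u|\le r\}$, $B_r=B_r(0)$, and
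\[
\chi_r=\sum_{y\in B_r}G(y),\qquad \gamma_r=\chi_r/r^d .
\]
The \emph{$r$-net} is $\lceil r\rceil\Zd$. Every site is within distance $r$ of it. We write $f(U)=\sum_{y\in U}f(y)$. Unless stated otherwise, $c$, $C$ and the constants in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $d$.

\subsection{The Crossover Theorem for the Ising model}

Fix $\beta_0\in[\beta_c/2,\beta_c)$ such that $\xi\ge10$ for all $\beta\in[\beta_0,\beta_c)$.

\begin{theorem}\label{thm:main}
Let $d\ge3$. Uniformly in $\beta\in[\beta_0,\beta_c)$ and $x\in\Zd\setminus\{0\}$,
\begin{equation}\label{main}
G(x)\asymp
\begin{cases}
\chi_{|x|}\,|x|^{-d}&(|x|\le\xi),\\[2pt]
\chi\, m^d\,(m|x|)^{-(d-1)/2}\,e^{-m|x|_\beta}&(|x|\ge\xi).
\end{cases}
\end{equation}
Moreover $\chi_\xi\asymp\chi$, and $\chi_R/\chi_r\gtrsim R/r$ for $1\le r\le R\le\xi$.
\end{theorem}

If $\chi_r$ is replaced by $r^{2-\eta}$ for $r\le\xi$, then \eqref{main} becomes \eqref{conj}. So the theorem is a form of the conjecture that does not presuppose a critical exponent. For $d=3$ we do not prove that $\eta$ exists, and for $d=3,4$ we do not prove that $\chi_r$ is comparable to its critical value when $r\le\xi$. Unlike those of \cite{LS26}, our estimates hold only up to constants.

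\begin{corollary}\label{cor:main}
Let $d\ge3$ and $\beta\in[\beta_0,\beta_c)$.
\begin{enumerate}
\item[(i)] For every $\phi>0$, the length $\xi_\phi=(\chi^{-1}\sum_x\|x\|_2^\phi G(x))^{1/\phi}$ obeys $\xi_\phi\asymp\xi$, with constants depending on $d$ and $\phi$.
\item[(ii)] The weight of the one-particle pole obeys $\lim_{n\to\infty}e^{mn}\sum_{x:x_1=n}G(x)\asymp m\chi$.
\item[(iii)] If $d\ge5$, then \eqref{conj} holds with $\eta=0$.
\end{enumerate}
At $\beta=\beta_c$ we have $G(x)\asymp\chi_{|x|}|x|^{-d}$ for all $x\ne0$. In particular, $G(2x)\asymp G(x)$.
\end{corollary}

\begin{proof}
Summing \eqref{main} gives (i). The limit in (ii) exists by the spectral representation (Section~\ref{sec:known}), and its order is given by Lemma~\ref{lem:slab} with $\hat x=\mu=e_1$ and $\theta=0$. For $d\ge5$, Duminil-Copin and Panis \cite[Theorem~1.4 and Section~1.2]{DP25} proved that $G(x)\asymp|x|^{2-d}$ for $2\le|x|\le L(\beta)$, where $L(\beta)\gtrsim\xi$. Thus $\chi_r\asymp r^2$ for $1\le r\le\xi$, which gives (iii). The last statement follows by letting $\beta\uparrow\beta_c$, since $G(x)$ is left-continuous in $\beta$.
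\end{proof}

These statements relate to earlier work as follows.
\begin{itemize}
\item For $d\ge4$ it is proved in \cite{DP25} that $\xi_\phi=\xi^{1+o(1)}$, and the estimates there give (i) for $d\ge5$. For $d=3$, to our knowledge, even the equality of the corresponding exponents was open.
\item For $d\ge5$, the bounds of \cite{DP25} are sharp below the correlation length. Item (iii) adds the exact rate and the OZ power beyond it, in all directions and without a lace expansion.
\item Aizenman and Duminil-Copin \cite{ADC21} proved that a positive proportion of scales are \emph{regular}, a notion that includes doubling of $G$. We obtain doubling at every scale.
\item For $d=3$ and $\beta=\beta_c$, Qiu \cite{Qiu26} proved that $G(x)-G(y)=o(\gamma_{|x|})$ when $|x|\to\infty$ and $\|x\|_2/\|y\|_2\to1$. Our lower bound turns this into $G(x)/G(y)\to1$.
\end{itemize}

\subsection{A Simon--Lieb inequality at every scale}

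For a finite set $H\subset\Zd$, let $G_H(x,y)$ be the two-point function on $H$ with free boundary condition. Let $\PP_H$ be the law of the sourceless double random current on $H$, so that $\PP_H(x\lra y)=G_H(x,y)^2$.

\begin{theorem}\label{thm:SL}
Let $d\ge3$, $\beta\in[\beta_0,\beta_c)$ and $r\le\xi$. For every finite $H\supset B_{4r}(u)$ and $x\in H\setminus B_{4r}(u)$,
\[
\PP_H(x\lra B_r(u))\lesssim\frac1{\chi_r}\sum_{y\in B_{4r}(u)}G_H(x,y)^2 .
\]
\end{theorem}

A union bound gives this without the factor $1/\chi_r$, which corresponds to the inequality of Simon and Lieb \cite{Sim80,Lie80}. The extra factor says that a cluster which reaches a box has mean volume at least $c\chi_r$ near that box, whatever the graph looks like elsewhere.

The proof has three ingredients. First, we delete the clusters of more and more random sites. This bounds a hitting probability in terms of the information about $\sigma_x$ that \emph{linear} functions of the spins carry in a family of random subgraphs. Second, we show that no subgraph carries much more linear information than the lattice itself. This is the key comparison, and it gives Theorem~\ref{thm:SL} up to a small power of the number of length scales' ratio involved. Third, an induction on the scale shows that clusters are rarely thin, which keeps that ratio bounded.

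The deletion process is modelled on stochastic localisation \cite{Eld13}, with Griffiths' inequality in the role that the inequality of \cite{DSS23} would play there. Linear information is used for the Ising model on trees in \cite{EKPS00}. Lemma~\ref{lem:spread} is an elementary relative of the broad--narrow decomposition of \cite{BG11}. Pairs of currents on different graphs appear in \cite{ADS15}, and a second moment for such a pair is split into one-cluster and two-cluster terms in \cite{Pei26}.

\subsection{Guide to the paper}

Section~\ref{sec:rc} collects the tools. Section~\ref{sec:comp} compares the lattice with its subgraphs, and Section~\ref{sec:boot} proves Theorem~\ref{thm:SL}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:below} for $|x|\lesssim\xi$. Section~\ref{sec:OZ} treats $|x|\gg\xi$ by means of an approximate OZ equation.

\section{Correlation inequalities and random currents}\label{sec:rc}

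\subsection{Known inequalities}\label{sec:known}

We identify a finite set $H\subset\Zd$ with the graph it induces, and set $G_H(x,y)=0$ if $x\notin H$ or $y\notin H$. We use the following facts.
\begin{itemize}
\item \emph{Griffiths' inequalities} \cite{Gri67,KS68}: $\langle\sigma_S\rangle_H\ge0$ increases with $H$, and $\langle\sigma_S\sigma_{S'}\rangle_H\ge\langle\sigma_S\rangle_H\langle\sigma_{S'}\rangle_H$. In particular $G(x)\le e^{-m|x|_\beta}$.
\item \emph{Newman's inequality} \cite{New75}: $\langle\sigma_{y_1}\cdots\sigma_{y_{2k}}\rangle_H$ is at most the sum over pairings of the products of two-point functions.
\item \emph{The Messager--Miracle-Sol\'e (MMS) inequalities} \cite{MMS77}: $G$ is nonincreasing in each $|x_i|$, and $G(x+e_1-e_i)\le G(x)$ if $x_1\ge x_i$. Hence $G(\|x\|_1e_1)\le G(x)\le G(|x|e_1)$.
\item \emph{The spectral representation} \cite[Proposition~5.3]{ADC21}: both $e^{mn}G(ne_1)$ and $e^{mn}\sum_{x:x_1=n}G(x)$ are nonincreasing in $n\ge0$.
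\item \emph{The sliding-scale infrared bound} \cite[Theorem~5.6]{ADC21}: $\chi_R\lesssim(R/r)^2\chi_r$ for $r\le R$. (The extension to $r<1$ is trivial.)
\end{itemize}
Since $d\ge3$, the last bound and the MMS inequalities give
\begin{equation}\label{basic}
\gamma_R\lesssim (r/R)\,\gamma_r\quad(r\le R),\qquad G(x)\lesssim\gamma_r\quad(|x|\ge r).
\end{equation}
Also $\chi_r\asymp\chi_R$ and $\gamma_r\asymp\gamma_R$ when $r\asymp R$. We use these without comment.

\subsection{Two currents on nested graphs}

A current $\mathbf n$ assigns a nonnegative integer to each edge. Its weight is $w(\mathbf n)=\prod_e\beta^{\mathbf n_e}/\mathbf n_e!$, and $\partial\mathbf n$ is its set of vertices of odd degree. Let $Z_H$ be the total weight of the sourceless currents on $H$. For $D\subset H$ and $S\subset H$, let $\MM^S_{D,H}$ give mass $w(\mathbf n_1)w(\mathbf n_2)/(Z_DZ_H)$ to each pair with $\mathbf n_1$ on $D$, $\mathbf n_2$ on $H$, $\partial\mathbf n_1=\emptyset$ and $\partial\mathbf n_2=S$. Its total mass is $\langle\sigma_S\rangle_H$. Sources are counted modulo $2$.

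We write $x\lra y$ if $x,y\in D$ are joined by \emph{edges of $D$} on which $\mathbf n_1+\mathbf n_2>0$, and $\Cl_x$ for the cluster of $x$. The switching lemma \cite{Aiz82}, in the form \cite[Lemma~2.2]{ADS15}, states that for functions of $\mathbf n_1+\mathbf n_2$ supported on $\{x\lra y\}$, one may add $\{x,y\}$ to both source sets without changing the sum.

\begin{lemma}
Let $\Gamma(y_1,\dots,y_k)=\langle\sigma_S\sigma_{y_1}\cdots\sigma_{y_k}\rangle_H$ and $\MM=\MM^S_{D,H}$. For sites of $D$,
\begin{align}
\MM(x\lra y)&=G_D(x,y)\Gamma(x,y),\label{sw2}\\
\MM(y_0\lra y_1\lra y_2\lra y_3)&\le\langle\sigma_{y_0}\sigma_{y_1}\sigma_{y_2}\sigma_{y_3}\rangle_D\,\Gamma(y_0,y_1,y_2,y_3),\label{sw4}\\
\MM(x_1\lra y_1\nlra x_2\lra y_2)&\le G_D(x_1,y_1)G_D(x_2,y_2)\,\Gamma(x_1,y_1,x_2,y_2).\label{sw22}
\end{align}
The same holds when $\MM$ and $\Gamma$ are both averaged over $S$.
\end{lemma}

\begin{proof}
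Switch once for \eqref{sw2} and twice for \eqref{sw4}. For \eqref{sw22}, switch twice and then fix $\mathbf n_2$, the cluster $\Cl_{x_1}$, and $\mathbf n_1$ on the edges touching it. Removing the sources $x_2,y_2$ from the rest of $\mathbf n_1$ produces the factor $G_{D\setminus\Cl_{x_1}}(x_2,y_2)\le G_D(x_2,y_2)$. Now drop the remaining constraints.
\end{proof}

\subsection{Deleting clusters}

Let $\MM_H^{xz}=\MM_{H,H}^{\{x\}\triangle\{z\}}$, so that $\PP_H=\MM_H^{xx}$. Let $D(U)$ be the set of sites of $H$ not connected to $U$. Both currents vanish on the edges leaving $D(U)$, so the weights factorise. Thus under $\PP_H$, given the clusters that meet $U$, the currents on $D(U)$ have law $\PP_{D(U)}$. We call this the \emph{Markov property}. The same factorisation and \eqref{sw2} give
\begin{equation}\label{del}
\begin{aligned}
\MM_H^{xz}(x\nlra U)&=\EE_H[G_{D(U)}(x,z)],\\
\MM_H^{xz}(x\lra y\nlra U)&=\EE_H[G_{D(U)}(x,y)G_{D(U)}(y,z)].
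\end{aligned}
\end{equation}
Order $U$ and decompose according to the first site of $U$ in $\Cl_x$. Then \eqref{del} and the Cauchy--Schwarz inequality give
\begin{equation}\label{CS}
\MM_H^{xz}(x\lra U)^2\le\PP_H(x\lra U)\,\PP_H(z\lra U).
\end{equation}
If $U$ separates $x$ from $z$, the left-hand side equals $G_H(x,z)^2$. Next, with $\Delta(y,y')=G_H(x,y)G_H(y,y')G_H(y',z)$,
\begin{equation}\label{second}
\Delta(y,y')\le\MM_H^{xz}(x\lra y\lra y')\le\Delta(y,y')+\Delta(y',y).
\end{equation}
The upper bound is in \cite[Appendix~A]{ADC21}. Both bounds follow from \eqref{del} with $U=\{y'\}$, because $a(b-b')\le ab-a'b'\le a(b-b')+b(a-a')$ when $0\le a'\le a$ and $0\le b'\le b$.

A \emph{ghost of intensity $t$ on $Q$} is an independent random set $\gh_t$ that contains each site of $Q$ independently with probability $1-e^{-t}$. It misses a set $\Cl$ with probability $e^{-t|\Cl\cap Q|}$.

\begin{lemma}\label{lem:ghost}
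Let $Q$ be finite, let $U$ be a further independent random set, and put $D_t=D(\gh_t\cup U)$. For a site $o$, let $v$ be the restriction of $G_{D_t}(o,\cdot)$ to $Q$, let $N=|\Cl_o\cap Q|$, and let $\Phi(t)=\EE_H[Ne^{-tN};o\nlra U]$. Then
\[
\Phi(t)=\EE_H\|v\|_2^2,\qquad-\Phi'(t)\ge\EE_H[v\cdot G_{D_t}v],\qquad\EE_H\sum_{y,y'\in Q}G_{D_t}(y,y')\le|Q|/t .
\]
\end{lemma}

\begin{proof}
The first two statements follow from the Markov property and \eqref{second}. Let $\psi(t)$ be the last expectation. By \eqref{del}, $-\psi'=\EE_H\sum_{y\in Q}(\sum_{y'\in Q}G_{D_t}(y,y'))^2\ge\psi^2/|Q|$. Integration gives the bound.
\end{proof}

\section{Comparison with subgraphs}\label{sec:comp}

Fix $p=41$, $\eps=10^{-4}/(p+d)$, and an integer $M$ with $M^\eps\ge(4\cdot3^d)^3$. A \emph{cube} is a set $P=sk+\{0,\dots,s-1\}^d$, where $k\in\Zd$ and the side $s=s_P$ is one of $1,M,M^2,\dots$. Let $\tilde P$ be the set of sites within distance $s_P$ of $P$.

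In this section all cubes have side at most $\ell$, and we assume for some $A\ge2$ that
\begin{equation}\tag{R}\label{R}
\chi_s\le A\,(s/s')\,\chi_{s'}\qquad(1\le s\le s'\le\ell).
\end{equation}
In Sections~\ref{sec:comp} and~\ref{sec:boot}, implicit constants do not depend on $A$.

\subsection{Linear information}

A triple $(y_1,y_2,y_3)\in P^3$ is \emph{spread in $P$} if $s_P=1$ or if its mutual distances are at least $s_P/M$. In either case $G(y_i-y_j)\lesssim\gamma_{s_P}$ for $i\ne j$. The next lemma lets us ignore nearby pairs in a third moment.

\begin{lemma}\label{lem:spread}
If $Q$ is a cube of side $r$ and $f\ge0$, then
\[
f(Q)^3\lesssim\sum_{P\subset Q}(r/s_P)^\eps\sum_{(y_1,y_2,y_3)\text{ spread in }P}f(y_1)f(y_2)f(y_3).
\]
\end{lemma}

\begin{proof}
Let $s_P\ge M$. If one of the $M^d$ children $P'$ of $P$ has $f(P')\ge f(P)/(4\cdot3^d)$, then $f(P)^3\le M^\eps f(P')^3$. Otherwise, pick the heaviest child, discard it and the children adjacent to it, and repeat twice. Less than half of the mass is discarded before the last pick. So we obtain three mutually non-adjacent children, each of mass at least $f(P)/(2M^d)$, and a triple with one site in each is spread in $P$. Start from $Q$ and descend until the second case occurs or a single site is reached.
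\end{proof}

Let $D$ be any finite set, $Q$ a cube of side $r$, $o$ a site, and $v=G_D(o,\cdot)$. For $t>0$, define the \emph{linear information}
\[
I_t(o,Q;D)=\max_{\nu:Q\to[0,\infty)}\bigl\{2\,\nu\cdot v-\nu\cdot G_D\nu-t^{-1}\|\nu\|_2^2\bigr\}.
\]
Let $\nu$ be the maximiser and put $w(y)=\nu(y)v(y)$. On the support of $\nu$ we have $v=G_D\nu+\nu/t$. Hence
\begin{equation}\label{KKT}
\nu\le tv,\qquad \sum_{y,y'\in P}\nu(y)G_D(y,y')\nu(y')\le w(P),\qquad I_t=w(Q)=\nu\cdot G_D\nu+t^{-1}\|\nu\|_2^2 .
\end{equation}
For cubes $P\subset Q$, set
\[
X_P=\sum_{y\in P}\nu(y)\ind\{o\lra y\},\qquad F=\max_{P\subset Q}\,(r/s_P)^{2\eps}\gamma_{s_P}w(P).
\]

\begin{lemma}\label{lem:third}
Let $\MM$ be an average over $S$ of measures $\MM^S_{D,H}$, and let $P\subset Q$. Suppose that $\Gamma(o,y_1,y_2,y_3)\le\Theta\gamma_{s_{P'}}$ for every triple spread in a cube $P'\subset P$. Then
\[
\MM[X_P^3]\lesssim\Theta\,w(P)\,(s_P/r)^{2\eps}F .
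\]
\end{lemma}

\begin{proof}
By Newman's inequality and \eqref{KKT}, the sum over $y_1,y_2,y_3\in P'$ of $\nu(y_1)\nu(y_2)\nu(y_3)\langle\sigma_o\sigma_{y_1}\sigma_{y_2}\sigma_{y_3}\rangle_D$ is at most $3w(P')^2$. Lemma~\ref{lem:spread} and \eqref{sw4} then give
\[
\MM[X_P^3]\lesssim\Theta\sum_{P'\subset P}\Bigl(\frac{s_P}{s_{P'}}\Bigr)^{\eps}\gamma_{s_{P'}}w(P')^2
\le\Theta F\Bigl(\frac{s_P}r\Bigr)^{2\eps}\sum_{P'\subset P}\Bigl(\frac{s_{P'}}{s_P}\Bigr)^{\eps}w(P').
\]
The last sum is $O(w(P))$.
\end{proof}

The following proposition is the key comparison. Its bounds do not depend on $D$.

\begin{proposition}\label{prop:key}
Let $H\supset D\cup\tilde Q$ and $b\in(0,1]$ satisfy
\begin{equation}\label{bcond}
\sum_{z\in B_s(y)}G_H(y,z)\ge b\chi_s\qquad(y\in Q,\ 1\le s\le r).
\end{equation}
Let $a$ and $\bar a$ be the maximum and the mean of $G_H(o,\cdot)$ over $\tilde Q$. If $\Lambda\ge A$ and $t\chi_r\le\Lambda$, then
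\[
F\lesssim b^{-3}\Lambda^{4\eps}a^2,\qquad I_t(o,Q;D)\lesssim b^{-3}\Lambda^{2\eps}a\bar a/\gamma_r .
\]
\end{proposition}

\begin{proof}
We may assume $o\in D$. Let $P\subset Q$ have side $s$, and let $\MM$ be the average over $z\in\tilde P$ of $\MM_{D,H}^{\{o\}\triangle\{z\}}$. Its total mass is the mean $\bar a_P\le a$ of $G_H(o,\cdot)$ over $\tilde P$. By \eqref{sw2} and \eqref{bcond}, $\MM[X_P]\gtrsim b\gamma_sw(P)$.

Now $\Gamma(o,y_1,y_2,y_3)$ is the average of $\langle\sigma_z\sigma_{y_1}\sigma_{y_2}\sigma_{y_3}\rangle_H$. By Newman's inequality, Lemma~\ref{lem:third} applies with $\Theta=C\gamma_s$. H\"older's inequality $\MM[X_P]^3\le\bar a_P^2\,\MM[X_P^3]$ therefore gives
\begin{equation}\label{holder}
(\gamma_sw(P))^2\lesssim b^{-3}\bar a_P^2\,(s/r)^{2\eps}F .
\end{equation}
If $P$ attains the maximum defining $F$, this says that $\gamma_sw(P)\lesssim b^{-3}a^2$. By \eqref{KKT} and \eqref{R}, we also have $\gamma_sw(P)\le t\chi_sa^2\le\Lambda^2(s/r)a^2$. The geometric mean of these two bounds, with weights $1-2\eps$ and $2\eps$, gives the bound on $F$. The bound on $I_t$ then follows from \eqref{holder} with $P=Q$.
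\end{proof}

\begin{corollary}\label{cor:thick}
Let $H\supset\tilde Q$ satisfy \eqref{bcond}, and let $\Lambda\ge A$. For every $H'\subset H$,
\[
\PP_{H'}\bigl(|\Cl_o\cap Q|\ge\chi_r/\Lambda\bigr)\lesssim b^{-3}\Lambda^{3\eps}a\bar a/\gamma_r .
\]
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:ghost} in $H'$. Testing the definition of $I_t$ with $\nu=tv/2$ gives $\EE I_t\ge\frac34t\Phi+\frac14t^2\Phi'$, that is,
\begin{equation}\label{ode}
(t^3\Phi(t))'\le4t\,\EE_{H'}[I_t(o,Q;D_t)].
\end{equation}
Take $U=\emptyset$. By Proposition~\ref{prop:key}, $t\Phi(t)\lesssim b^{-3}\Lambda^{2\eps}a\bar a/\gamma_r$ for $t\le\Lambda/\chi_r$. For $t\le1/\chi_r$ we use instead $\Phi(t)\le\Phi(0)\lesssim r^da\bar a$. The probability in question is at most $2\EE[1-e^{-\Lambda N/\chi_r}]=2\int_0^{\Lambda/\chi_r}\Phi(t)\,dt$, and $\log\Lambda\lesssim\Lambda^\eps$.
\end{proof}

\subsection{Clusters that meet two cubes}

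Summing Corollary~\ref{cor:thick} over the sites of a ghost would give the bound $\Lambda^{3\eps}(r/R)\lambda\chi_R$ in the next proposition. This just fails to suffice when $d=3$, so we gain a power.

\begin{proposition}\label{prop:two}
Let $Q,Q'$ be cubes of sides $r\le R$ at distance at least $3R$, and let $\Lambda\ge\max\{A,R/r\}$. Let $\gh$ be a ghost of intensity $\lambda$ on $Q'$. For every finite $H'$,
\[
\PP_{H'}\bigl(\exists\,\Cl:\ |\Cl\cap Q|\ge\chi_r/\Lambda,\ \Cl\cap\gh\ne\emptyset\bigr)
\lesssim\Lambda^{5\eps}\Bigl[\frac rR(\lambda\chi_R)^{2/3}+\Bigl(\frac rR\Bigr)^{3/2}\lambda\chi_R\Bigr].
\]
\end{proposition}

\begin{proof}
\emph{Step 1: a fixed subgraph.} Let $D$ be finite and $t\chi_r\le\Lambda$. Put $I_y=I_t(y,Q;D)$ and $N_D=R^{-d}\sum_{y,y'\in Q'}G_D(y,y')$. We claim that
\begin{equation}\label{quenched}
\sum_{y\in Q'}I_y\lesssim\Lambda^{4\eps}\chi_R\frac{\gamma_R}{\gamma_r}\Bigl[\Bigl(\frac{N_D}{\chi_R}\Bigr)^{1/3}+\Bigl(\frac{\gamma_R}{\gamma_r}\Bigr)^{1/2}\Bigr].
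\end{equation}
Write $v^y,\nu^y,w^y,X^y$ for $v,\nu,w,X_Q$ when $o=y$. Choose $H\supset D$ so large that $G_H\ge G/2$ for pairs of sites in $\tilde Q\cup\tilde Q'$. Proposition~\ref{prop:key} gives $F\le F_*:=C\Lambda^{4\eps}\gamma_R^2$ for every $o\in Q'$. It follows that, for $y,y'\in Q'$ and $x'\in Q$,
\begin{equation}\label{three}
I_y\le F_*/\gamma_r,\qquad \nu^y\cdot v^{y'}\le F_*/\gamma_r,\qquad\sum_{x\in Q}w^y(x)G(x-x')\lesssim F_* .
\end{equation}
For the second bound, test $I_{y'}$ with $\nu^y$ and use \eqref{KKT}, which gives $2\nu^y\cdot v^{y'}\le I_y+I_{y'}$. For the third, the sites at distance of order $s$ from $x'$ lie in $O(1)$ cubes of side $s$ and contribute $O((s/r)^{2\eps}F_*)$.

Let $\MM$ be the average of $\MM_{D,H}^{\{z,z'\}}$ over $z\in\tilde Q$ and $z'\in\tilde Q'$. Its total mass is $O(\gamma_R)$. Below, $x,x_i\in Q$ and $y,y_i\in Q'$. Griffiths' inequality gives $\Gamma(x,y)\gtrsim\gamma_r\gamma_R$. In Newman's inequality, each pair that joins $\tilde Q$ to $\tilde Q'$ costs $O(\gamma_R)$. Hence
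\begin{gather}
\Gamma(y,x_1,x_2,x_3)\lesssim\gamma_r\gamma_R\gamma_s,\qquad\Gamma(x,y_1,y_2,y_3)\lesssim\gamma_r\gamma_R\gamma_s,\label{G13}\\
\Gamma(x_1,y_1,x_2,y_2)\lesssim\gamma_R\,[\gamma_r+G(x_1-x_2)]\,[\gamma_R+G(y_1-y_2)],\label{G22}
\end{gather}
where in \eqref{G13} the triple is spread in a cube of side $s$.

By \eqref{sw2}, $\MM[X^y]\gtrsim\gamma_r\gamma_RI_y$. By Lemma~\ref{lem:third}, $\MM[(X^y)^3]\lesssim\gamma_r\gamma_RI_yF_*$. So if $C_1$ is a large constant, $\bar X^y=\min\{X^y,C_1\sqrt{F_*}\}$ satisfies
\begin{equation}\label{first}
\MM[\bar X^y]\gtrsim\gamma_r\gamma_RI_y .
\end{equation}
For a cluster $\Cl$, let $W_\Cl=\sum_{y\in\Cl\cap Q'}\bar X^y$. By expanding the square of the left-hand side, we see that
\begin{equation}\label{split}
\sum_{y\in Q'}\bar X^y\le\max_\Cl W_\Cl+\Bigl(\sum_{\Cl\ne\Cl'}W_\Cl W_{\Cl'}\Bigr)^{1/2}.
\end{equation}

For the first term, apply Lemma~\ref{lem:spread} to each $W_\Cl$ and bound $\bar X^{y_1}\bar X^{y_2}\bar X^{y_3}$ by $C_1^2F_*X^{y_1}$. For a triple spread in a cube of side $s$, \eqref{sw4}, \eqref{G13}, Newman's inequality and \eqref{three} give
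\[
\MM[X^{y_1};y_1\lra y_2\lra y_3]\lesssim\gamma_R\gamma_sF_*\sum_{i<j}G_D(y_i,y_j).
\]
Summing over triples and cubes, and using $\chi_s\le\chi_R\min\{1,As/R\}$, we obtain
\[
\MM\Bigl[\sum_\Cl W_\Cl^3\Bigr]\lesssim F_*^2\chi_RN_D\sum_{s=M^j\le R}(R/s)^\eps\chi_s\lesssim A^\eps F_*^2\chi_R^2N_D .
\]
By H\"older's inequality, the first term of \eqref{split} has integral $O(\Lambda^{3\eps}\gamma_R^2\chi_R(N_D/\chi_R)^{1/3})$.

For the second term, \eqref{sw22}, \eqref{G22} and \eqref{three} give $\MM[\sum_{\Cl\ne\Cl'}W_\Cl W_{\Cl'}]\lesssim F_*^2\chi_R^2/\gamma_r$. By the Cauchy--Schwarz inequality, that term has integral $O(\Lambda^{4\eps}\gamma_R^2\chi_R(\gamma_R/\gamma_r)^{1/2})$. With \eqref{first}, this proves \eqref{quenched}.

\emph{Step 2: two ghosts.} Let $N=|\Cl\cap Q|$ and $N'=|\Cl\cap Q'|$. The probability in the proposition is at most
\[
2\,\EE_{H'}\sum_\Cl(1-e^{-\Lambda N/\chi_r})(1-e^{-\lambda N'})=2\int_0^\lambda du\int_0^{\Lambda/\chi_r}dt\sum_{y\in Q'}\Phi_{y,u}(t).
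\]
Here $\Phi_{y,u}$ is the function of Lemma~\ref{lem:ghost} with $o=y$ and with $U$ a ghost of intensity $u$ on $Q'$. The last part of that lemma, with the two ghosts exchanged, gives $\EE N_{D_t}\le1/u$. By \eqref{ode}, \eqref{quenched}, \eqref{basic} and Jensen's inequality,
\[
t\sum_{y\in Q'}\Phi_{y,u}(t)\lesssim\Lambda^{4\eps}\chi_R\frac rR\bigl[(u\chi_R)^{-1/3}+(r/R)^{1/2}\bigr].
\]
Use this for $t\ge1/(\Lambda\chi_r)$. For smaller $t$, use $\Phi_{y,u}\lesssim r^d\gamma_R^2$ and $\Lambda\ge R/r$. Integration completes the proof.
\end{proof}

\section{Bootstrap argument: proof of Theorem~\ref{thm:SL}}\label{sec:boot}

Call $(H,x)$ \emph{admissible} for $B_r(u)$ if $H\supset B_{4r}(u)$ is finite and $x\in H\setminus B_{4r}(u)$. Write $\Sigma_x(U)=\sum_{y\in U}G_H(x,y)^2$. We consider two statements, each for all $u$ and all admissible $(H,x)$. In the first, $\gh$ is a ghost on $B_{2r}(u)$ of any intensity $\lambda\in(0,1]$.
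\begin{align}
\sum_{y\in B_r(u)}\PP_H(x\lra y\nlra\gh)&\le\Bigl(\frac A{\lambda\chi_r}\Bigr)^p\,\Sigma_x(B_{2r}(u)),\tag{T$_r$}\\
\PP_H(x\lra B_r(u))&\le\frac{A^{1/64}}{\chi_r}\,\Sigma_x(B_{4r}(u)).\tag{V$_r$}
\end{align}

\begin{proposition}\label{prop:boot}
There is $A=A(d)$ such that {\rm(T$_r$)} and {\rm(V$_r$)} hold for all $0<r\le\xi$.
\end{proposition}

This contains Theorem~\ref{thm:SL}. Both statements are trivial for $r\le10^3$ if $A^{1/64}\ge2001^d$. For the rest of the section we fix $\ell\in[10^3,\xi]$, assume both statements for all $r\le\ell/2$, and prove them for $r=\ell$. We take $A$ large enough to absorb finitely many constants that depend only on $d$.

\subsection{Consequences of the induction hypothesis}

\begin{lemma}\label{lem:reg}
If {\rm(V$_r$)} holds and $1\le r\le R/10$, then
\[
\chi_r\lesssim A^{1/64}e^{2mR}\,(r/R)\,R^dG(\lfloor R/2\rfloor e_1).
\]
In particular, \eqref{R} holds.
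\end{lemma}

\begin{proof}
Cover $\{|y|=\lfloor R\rfloor\}$ by $O((R/r)^{d-1})$ balls $B_r(u)$ centred on it. Each $B_{4r}(u)$ lies in $\{R/2\le|y|\le2R\}$. Apply \eqref{CS} and (V$_r$) to each ball and let $H\uparrow\Zd$. For large $n$, this gives
\[
G(ne_1)\lesssim(R/r)^{d-1}A^{1/64}\chi_r^{-1}r^d\,G(\lfloor R/2\rfloor e_1)\,G((n-\lfloor2R\rfloor)e_1).
\]
By iteration and the definition of $m$, the coefficient of the last factor is at least $ce^{-2mR}$. This is the first claim. Since $R^dG(\lfloor R/2\rfloor e_1)\lesssim\chi_R$ and $\ell\le\xi$, it gives \eqref{R} for $s\le s'/10$. For $s>s'/10$, \eqref{R} is trivial.
\end{proof}

\begin{lemma}\label{lem:thin}
Suppose {\rm(T$_s$)} holds for all $s\le r/4$. If $(H,x)$ and $(H,z)$ are admissible for $B_r(u)$, then for all $N>0$,
\[
\MM_H^{xz}\bigl(x\lra B_r(u),\ |\Cl_x\cap B_{2r}(u)|\le N\bigr)\lesssim\frac1N\Bigl(\frac{AN}{\chi_r}\Bigr)^p\sqrt{\Sigma_x(B_{2r}(u))\,\Sigma_z(B_{2r}(u))}.
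\]
\end{lemma}

\begin{proof}
On the event, pick $y_0\in\Cl_x\cap B_r(u)$. Let $r_j=8^{-j}r$, $V_j=|\Cl_x\cap B_{r_j}(y_0)|$ and $q=8^{-4}$. Let $j\ge0$ be the first index with $V_{j+1}\ge qV_j$. It exists because $V_j=1$ eventually, and $V_j\le q^jN$.

Put $s=r_j/4$, choose $u'$ in the $r_{j+1}$-net within distance $r_{j+1}$ of $y_0$, and choose a power $n$ of $2$ with $V_j\le n<2V_j$. Then $B_{2s}(u')\subset B_{2r}(u)$, $B_{4s}(u')\subset B_{4r}(u)$, and
\[
|\Cl_x\cap B_s(u')|\ge qn/2,\qquad|\Cl_x\cap B_{2s}(u')|\le n .
\]
For fixed $j,u',n$, let $\gh$ have intensity $1/n$ on $B_{2s}(u')$. By Markov's inequality, \eqref{del}, the Cauchy--Schwarz inequality and (T$_s$), the last event has mass at most
\[
\frac{2e}{qn}\sum_{y\in B_s(u')}\MM_H^{xz}(x\lra y\nlra\gh)\lesssim\frac1n\Bigl(\frac{An}{\chi_s}\Bigr)^p\sqrt{\Sigma_x(B_{2s}(u'))\,\Sigma_z(B_{2s}(u'))}.
\]
Sum over $u'$, using the Cauchy--Schwarz inequality and the bounded overlap of the balls. Then sum over $n\le2q^jN$, and finally over $j$. Since $\chi_s\gtrsim64^{-j}\chi_r$ and $q^{p-1}64^p<1$, the last sum converges.
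\end{proof}

\begin{lemma}\label{lem:cross}
Let $1\le r\le\ell$, $H\supset B_{20r}(u)$ and $N\le\chi_r/A$. Under $\PP_H$, the probability that some cluster meets both $B_{4r}(u)$ and $B_{20r}(u)^c$, and has at most $N$ sites in $B_{20r}(u)$, is $O(A^3N/\chi_r)$.
\end{lemma}

\begin{proof}
Such a cluster meets $B_r(u_1)$ and $B_r(u_2)$ for two points $u_1,u_2\in B_{16r}(u)$ of the $r$-net with $|u_1-u_2|\ge8r$. There are $O(1)$ such pairs. Let $N_i=|\Cl\cap B_{2r}(u_i)|$, and label the points so that $N_2\le N_1$. For a power $n\le2N$ of $2$, the expected number of such clusters with $n/2<N_2\le n$ is at most
\[
\frac2n\sum_{x\in B_{2r}(u_1)}\PP_H\bigl(x\lra B_r(u_2),\ |\Cl_x\cap B_{2r}(u_2)|\le n\bigr)\lesssim\frac{r^d}{n^2}\Bigl(\frac{An}{\chi_r}\Bigr)^pr^d\gamma_r^2\lesssim\frac{A^3n}{\chi_r},
\]
by Lemma~\ref{lem:thin}. Now sum over $n$.
\end{proof}

\subsection{Thin clusters: proof of (T$_\ell$)}

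A crossing cluster visits many small boxes, and (V$_r$) gives it volume in each of them. To use (V$_r$) in the presence of a ghost, we must show that the clusters of the ghost usually avoid these boxes.

Take $u=0$ in (T$_\ell$), and put $\Sigma=\Sigma_x(B_{2\ell})$ and $\Lambda=\lambda\chi_\ell$. We may assume $\Lambda\ge A$. Set
\[
K=\Lambda^{1/4},\qquad r=\ell/K,\qquad\Lambda'=\Lambda^{p+d+4},\qquad j_*=32(p+1).
\]
Since $\Lambda\le\chi_\ell\lesssim\ell^2$, we have $r\gtrsim K$, so $r\ge1$. For $0\le j\le j_*$, let $U_j=B_{(2-j/j_*)\ell}$, let $\gh_j$ be a ghost on $B_{2\ell}$ of intensity $\lambda_j=2^jK^{-3/4}/\chi_r$, and let
\[
\Phi_j=\sum_{y\in U_j}\PP_H(x\lra y\nlra\gh_j).
\]
We will prove that
\begin{equation}\label{rec}
\Phi_{j+1}\le CA^{1/64}K^{-1/4}\,\Phi_j+C\Lambda^{-p-1}\Sigma .
\end{equation}
The first coefficient is at most $\Lambda^{-1/32}$, and $\Phi_0\le\Sigma$. So \eqref{rec} gives $\Phi_{j_*}\le\Lambda^{-p}\Sigma$. Also $\lambda_{j_*}\chi_\ell\lesssim K^{5/4}$, so $\lambda_{j_*}\le\lambda$, and (T$_\ell$) follows.

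Fix $j<j_*$ and write $\gh=\gh_j$. For $u\in B_{2\ell}$ in the $r$-net, let
\[
\gh^u=\gh\setminus B_{100r}(u),\qquad\mathcal I_u=\{B_{4r}(u)\lra\gh^u\}.
\]
Let $\mathcal B$ be the event that, for some such $u$, a cluster that meets $\gh$ is as in Lemma~\ref{lem:cross} with $N=\chi_r/\Lambda'$. This event is determined by $\gh$ and the clusters that meet it, and
\[
\PP_H(\mathcal B)\lesssim K^dA^3/\Lambda'\le\Lambda^{-p-1}.
\]

\emph{The ghost usually avoids a given box.} Let $E_\Cl=\{\Cl_x=\Cl,\ \Cl\cap\gh=\emptyset\}$. Given $E_\Cl$, the other clusters have law $\PP_{H\setminus\Cl}$. On $E_\Cl\cap\mathcal I_u\setminus\mathcal B$, one of them meets $\gh^u$ and has more than $\chi_r/\Lambda'$ sites in $B_{20r}(u)$.

Cover $B_{20r}(u)$ by $O(1)$ cubes $Q$ with side in $(r/M,r]$. Cover each $y\in B_{2\ell}\setminus B_{100r}(u)$ by the largest cube $Q'\ni y$ of side $R\le|y-u|/10$. This uses $O(\log K)$ cubes $Q'$, each at distance at least $3R$ from every $Q$. Since $\lambda_j\chi_R\lesssim K^{-3/4}(R/r)^2$ and $R/r\le K$, Proposition~\ref{prop:two} gives
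\[
\PP_H(\mathcal I_u\setminus\mathcal B\mid E_\Cl)\lesssim(\Lambda')^{5\eps}\,(K^{-1/6}+K^{-1/4})\log K .
\]
By the choice of $\eps$, this probability is at most $1/4$ when $A$ is large. Call $\Cl$ \emph{good} if $\PP_H(\mathcal B\mid E_\Cl)\le1/4$. For good $\Cl$, we have $\PP_H(\mathcal I_u^c\mid E_\Cl)\ge1/2$ for every $u$.

\emph{Counting boxes.} Let $\mathcal N$ be the set of net points with $B_{100r}(u)\subset U_j$. If $x\lra U_{j+1}$, then $\Cl_x$ meets $B_r(u)$ for at least $cK$ points $u\in\mathcal N$. Hence
\begin{equation}\label{count}
K\,\PP_H(\Cl_x\text{ good},\ x\lra U_{j+1},\ x\nlra\gh)\lesssim\sum_{u\in\mathcal N}\PP_H(x\lra B_r(u),\ \mathcal I_u^c).
\end{equation}
On $\mathcal I_u^c$, the graph $D(\gh^u)$ contains $B_{4r}(u)$. By the Markov property and (V$_r$), the summand is at most $A^{1/64}\chi_r^{-1}\EE_H[N_u;x\nlra\gh^u]$, where $N_u=|\Cl_x\cap B_{100r}(u)|$. In any graph, \eqref{second} gives $\EE N_u^2\le2\chi_{200r}\EE N_u$. Since $\lambda_j\chi_{200r}\le1/4$, it follows that
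\[
\EE_H[N_u;x\nlra\gh^u]\le2\,\EE_H[N_ue^{-\lambda_jN_u};x\nlra\gh^u]=2\,\EE_H[N_u;x\nlra\gh].
\]
So the right-hand side of \eqref{count} is $O(A^{1/64}\Phi_j/\chi_r)$.

\emph{Conclusion.} Let $N=|\Cl_x\cap B_{2\ell}|$. Since $\lambda_{j+1}=2\lambda_j$ and $Ne^{-\lambda_jN}\le1/\lambda_j$,
\[
\Phi_{j+1}\le\lambda_j^{-1}\PP_H(\Cl_x\text{ good},\ x\lra U_{j+1},\ x\nlra\gh)+\EE_H[N;\ \Cl_x\text{ not good},\ x\nlra\gh].
\]
The first term is $O(A^{1/64}K^{-1/4}\Phi_j)$. The second is at most
\[
4\,\EE_H[N;\ x\nlra\gh,\ \mathcal B]=4\,\EE_H\Bigl[\ind_{\mathcal B}\sum_{y\in B_{2\ell}}G_{D(\gh)}(x,y)^2\Bigr]\le4\,\PP_H(\mathcal B)\,\Sigma .
\]
This proves \eqref{rec}, and hence (T$_\ell$). \qed

\subsection{Hitting probabilities: proof of (V$_\ell$)}

Let $10\le r\le\ell$, let $(H',x)$ be admissible for $B_r(u)$, and let $H\supset H'$ satisfy \eqref{bcond} for all $y\in B_{3r}(u)$. Let $a$ be the maximum and $a_2$ the root mean square of $G_H(x,\cdot)$ over $B_{3r}(u)$. Then
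\begin{equation}\label{star}
\PP_{H'}(x\lra B_r(u))\lesssim b^{-3}A^{6\eps}\,a\,a_2/\gamma_r .
\end{equation}
Indeed, by Lemma~\ref{lem:thin}, clusters with at most $\chi_r/A^2$ sites in $B_{2r}(u)$ contribute $O(a_2^2/\gamma_r)$. For the other clusters, cover $B_{2r}(u)$ by $O(1)$ cubes with side in $(r/(10M),r/10]$ and apply Corollary~\ref{cor:thick} with $\Lambda=CA^2$.

We first apply \eqref{star} with $H$ so large that $b=1/2$. Let $\partial_y=\{y':|y'-y|=\lfloor\ell/2\rfloor\}$, and cover this set by $O(1)$ balls of radius $\ell/20$ centred on it. Since then $a\lesssim\gamma_\ell$,
\begin{equation}\label{arm}
\PP_{H'}(y\lra\partial_y)\lesssim A^{6\eps}\gamma_\ell\qquad(H'\supset B_\ell(y)).
\end{equation}

Now let $(H,x)$ be admissible for $B_\ell$, let $y\in B_{3\ell}$, and put $\Sigma=\Sigma_x(B_{4\ell})$. We estimate $b$ and $a$ for this $H$.

For $z\in B_{\ell/2}(y)$, apply \eqref{del}, \eqref{CS} and \eqref{arm} in a large box $H''$, with $U=H''\setminus H$. Letting $H''\uparrow\Zd$ gives $G(z-y)-G_H(y,z)\lesssim A^{6\eps}\gamma_\ell$. By \eqref{basic}, it follows that $\sum_{z\in B_s(y)}G_H(y,z)\ge\chi_s/2$ for $s\le cA^{-6\eps}\ell$. By the sliding-scale bound, \eqref{bcond} therefore holds for all $s\le\ell$ with $b=cA^{-12\eps}$.

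Next, $\partial_y$ separates $y$ from $x$. By \eqref{CS}, (V$_{\ell/20}$) and \eqref{arm},
\[
G_H(x,y)^2\lesssim\frac{A^{1/64}\Sigma}{\chi_\ell}\,A^{6\eps}\gamma_\ell,\qquad\text{so}\qquad a\lesssim A^{1/128+3\eps}(\Sigma/\ell^d)^{1/2}.
\]
Finally, \eqref{star} with $r=\ell$ and $H'=H$ gives $\PP_H(x\lra B_\ell)\lesssim A^{1/128+45\eps}\Sigma/\chi_\ell$. Since $45\eps<1/128$, this implies (V$_\ell$) for large $A$. The proof of Proposition~\ref{prop:boot} is complete. \qed

\section{Up to the correlation length}\label{sec:below}

From now on $A$ is a constant. The bound $\chi_R/\chi_r\gtrsim R/r$ of Theorem~\ref{thm:main} is \eqref{R} with $\ell=\xi$. The next proposition gives the rest of the theorem when $m|x|$ is bounded.

\begin{proposition}\label{prop:below}
\begin{enumerate}
\item[(i)] For each $L\ge1$, we have $G(x)\asymp\gamma_{|x|}$ for $1\le|x|\le L\xi$, with constants depending on $d$ and $L$.
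\item[(ii)] We have $G(x)\lesssim\gamma_\xi e^{-m|x|}$ for $|x|\ge\xi$. In particular, $\chi\asymp\chi_\xi$.
\item[(iii)] (Harnack inequality.) If $|x|,|y|\ge\xi$ and $|x-y|\le\xi$, then $G(x)\asymp G(y)$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (i), the upper bound is in \eqref{basic}. For the lower bound, use $G(x)\ge G(\|x\|_1e_1)$ and Lemma~\ref{lem:reg} with $R=\max\{10,2\|x\|_1\}$ and $r=\min\{R/10,\xi\}$. Part (ii) follows from $G(x)\le G(|x|e_1)$, the spectral representation and \eqref{basic}.

For (iii), let $|x|\ge2d\xi$ and $s=\lfloor\xi\rfloor$. By symmetry, take $x_1=|x|$ and all $x_i\ge0$. Transfer units from the first coordinate to the coordinates smaller than $s$. By the MMS inequalities, we reach $x'\in B_{ds}(x)$ with all coordinates at least $s$ and with $G(x')\ge G(x)$. Then $G\ge G(x)$ on $U=x'-\{0,\dots,s\}^d$.

Suppose that $(d+2)\xi\le|z-x|\le(d+5)\xi$, and let $N=|\Cl_0\cap U|$. As $H\uparrow\Zd$, (i), \eqref{sw2} and \eqref{second} give $\MM^{0z}_H[N]\gtrsim\gamma_\xi G(U)$ and $\MM^{0z}_H[N^2]\lesssim\chi\gamma_\xi G(U)$. By the Cauchy--Schwarz inequality,
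\[
G(z)\gtrsim\gamma_\xi G(U)/\chi\gtrsim G(x).
\]
Two such steps lead from $x$ to $y$, and from $y$ to $x$, when $|x|\ge10d\xi$. For smaller $|x|$, use (i).
\end{proof}

\section{Beyond the correlation length}\label{sec:OZ}

In this section, lengths are measured in units of $\xi$. The lattice is thus $m\Zd$, and $G(y)\le e^{-|y|_\beta}$. Since $\MM_H^{0z}[|\Cl_0|]\le(G*G)(z)<\infty$, the laws of $\Cl_0$ converge, for all $z$, along some sequence $H\uparrow\Zd$. We write $\MM^{0z}$ for the limits. The finite-volume inequalities used below pass to this limit.

Fix a lattice point $x\ne0$ and let $\hat x=x/|x|_\beta$. Choose $\mu\in\mathbb R^d$ with $\mu\cdot\hat x=1$ and $\mu\cdot y\le|y|_\beta$ for all $y$. Then $\|\mu\|_\infty\le1\le\|\mu\|_1$. Define
\[
h(y)=\mu\cdot y,\qquad y^\perp=y-h(y)\hat x,\qquad g(y)=\chi^{-1}G(y)e^{h(y)},\qquad S_n=\{n\le h<n+1\}.
\]
By Proposition~\ref{prop:below}, it remains to prove that
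\begin{equation}\label{goal}
g(x)\asymp m^dh(x)^{-(d-1)/2}
\end{equation}
when $h(x)$ exceeds a large constant. The letter $\theta$ always denotes a vector orthogonal to $\hat x$, so that $\theta\cdot y=\theta\cdot y^\perp$ and $|y^\perp|\asymp\max_{|\theta|=1}\theta\cdot y$. Let $n_0=10d$.

\subsection{Sums over slabs}

Let $n\ge n_0$, $h(z)\ge n+n_0$ and $\tilde S_n=\{|h-n|<n_0/2\}$. Every path from $0$ to $z$ meets $S_n$. Cover $S_n$ by unit balls $B_1(u)$ with bounded overlap. Then $B_2(u)\subset\tilde S_n$ and $0,z\notin B_5(u)$. To each ball, apply Lemma~\ref{lem:thin}, or else \eqref{CS} and Theorem~\ref{thm:SL}, and then use the Harnack inequality. For every $\kappa\in(0,\infty]$, this gives
\begin{equation}\label{SL}
\chi^{-1}e^{h(z)}\,\MM^{0z}\bigl(|\Cl_0\cap\tilde S_n|\le\kappa\chi\bigr)\lesssim\min\{1,\kappa\}^{p-1}\sum_{y\in\tilde S_n}g(y)g(z-y).
\end{equation}
For $\kappa=\infty$, the left-hand side is $g(z)$.

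\begin{lemma}\label{lem:slab}
For $\|\theta\|_1\le1/2$, let $Z_n(\theta)=\sum_{y\in S_n}g(y)e^{\theta\cdot y}$. There is a convex function $f$, with $0\le f\le1$ and $f(0)=0$, such that $Z_n(\theta)\asymp e^{nf(\theta)}$ for all integers $n\ge0$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:below}, $Z_n\asymp1$ for bounded $|n|$. There is a lattice vector $e$ with $|e|\le d$ and $h(e)\in[1/3,1/2]$. Translating by $\pm e,\pm2e,\pm3e$ and using the Harnack inequality gives $Z_{n+1}\asymp Z_n$. Summing \eqref{SL} with $\kappa=\infty$ then gives $Z_{n+n'}\lesssim Z_nZ_{n'}$.

For the converse, let $\MM$ be the sum of $\chi^{-1}e^{h(z)+\theta\cdot z}\MM^{0z}$ over $z\in S_{n+n'}\cup S_{n+n'+1}$, and let $N=|\Cl_0\cap S_n|/\chi$. Then $\MM[1]\lesssim Z_{n+n'}$ and $\MM[N]\ge Z_nZ_{n'}$. By \eqref{second}, $\MM[N^2]\lesssim Z_n(Z_{-1}+Z_0)Z_{n'}$. The Cauchy--Schwarz inequality gives $Z_{n+n'}\gtrsim Z_nZ_{n'}$.

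By Fekete's lemma, $Z_n\asymp e^{nf}$, where $f=\lim n^{-1}\log Z_n$ is convex. Since $g(kx)=e^{-o(k)}$ as $k\to\infty$, we have $f\ge0$. Since $\chi g(y)\le\min\{1,e^{h(y)-|y|}\}$, we have $f(0)\le0$ and $f\le1$.
\end{proof}

With the Harnack inequality, the lemma shows that $g(y)\lesssim m^d$ whenever $h(y)\ge n_0$.

\subsection{An approximate Ornstein--Zernike equation}

Let $T$ be large, and put
\[
\delta=\tfrac1{40},\qquad t=T^{-1+\delta},\qquad\omega=t^2T=T^{-1+2\delta},\qquad U=\{n_0\le h<T\}.
\]
Let $\gh$ contain each site of $U$ independently with probability $t/\chi$. Order $U$ by $h$, breaking ties arbitrarily, and let $\gh_{\prec y}$ be the part of $\gh$ before $y$. Define
\[
J(y)=t\chi^{-1}e^{h(y)}\,\MM^{0y}(0\nlra\gh_{\prec y})\,\ind_U(y).
\]

\begin{lemma}\label{lem:renewal}
There is a function $E\ge0$ supported on $U$ such that, for $\|\theta\|_1\le1/2$,
\begin{gather}
|g(z)-(J*g)(z)|\le(E*g)(z)\qquad(h(z)\ge T),\label{ren}\\
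\sum_yE(y)e^{\theta\cdot y-f(\theta)h(y)}\lesssim\omega,\qquad\sum_yJ(y)e^{\theta\cdot y-f(\theta)h(y)}=1+O(\omega),\label{norm}\\
\sum_{y\in S_n}J(y)e^{\theta\cdot y}\lesssim t(1+tn)^{1-p}e^{nf(\theta)},\qquad\sum_{y\in S_n\cap U}|tg(y)-J(y)|\lesssim t^2n .\label{Jslab}
\end{gather}
\end{lemma}

\begin{proof}
Let $4n_0\le k\le T$ and $h(z)\ge k$. The set $\{n_0\le h<k\}$ contains $k'\asymp k$ disjoint slabs $\tilde S_n$ to which \eqref{SL} applies. If $N_i$ are the volumes of $\Cl_0$ in these slabs, then $\Cl_0$ misses the ghost there with probability at most
\[
e^{-t\sum_iN_i/\chi}\le\frac1{k'}\sum_ie^{-k'tN_i/\chi}.
\]
Integrating \eqref{SL} over $\kappa$ gives
\begin{equation}\label{kill}
\chi^{-1}e^{h(z)}\MM^{0z}(0\nlra\gh\cap\{h<k\})\lesssim\frac{(kt)^{1-p}}k\sum_{n_0\le h(y)<k}g(y)g(z-y).
\end{equation}
With $J\le tg$ and Lemma~\ref{lem:slab}, this proves the first bound in \eqref{Jslab}. The second follows from the union bound $tg(y)-J(y)\le t^2\sum_{y'\prec y}g(y')g(y-y')$.

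In finite volume, decompose according to the first site of $\gh$ in $\Cl_0$. With $D_y=D(\gh_{\prec y})$, \eqref{del} gives
\[
G_H(0,z)=\MM_H^{0z}(0\nlra\gh)+\frac t\chi\sum_{y\in U}\EE_H[G_{D_y}(0,y)G_{D_y}(y,z)].
\]
Replacing $G_{D_y}(y,z)$ by $G_H(y,z)$ increases the expectation by at most
\[
G(y)\,\MM_H^{yz}(y\lra\gh_{\prec y})\le G(y)\,\frac t\chi\sum_{y'\prec y}G(y'-y)G(z-y').
\]
With \eqref{kill} for $k=T$, this proves \eqref{ren} for
\[
E(y')=t^2\sum_{y\succ y'}g(y)g(y'-y)+C\,T^{-1}(tT)^{1-p}g(y')\qquad(y'\in U).
\]
The function $g(y)e^{\theta\cdot y-f(\theta)h(y)}$ has mass of order $1$ on each $S_n$ with $n\ge0$. By Proposition~\ref{prop:below}(ii), it has mass $O(1)$ on $\{h\le0\}$. Since $(tT)^{1-p}=T^{-1}$, the first part of \eqref{norm} follows. For the second, multiply \eqref{ren} by $e^{\theta\cdot z-f(\theta)h(z)}$, sum over $T\le h(z)<n$, and let $n\to\infty$. The sums grow linearly in $n$, while the boundary terms are $O(T)$.
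\end{proof}

Let $Y$ be a random vector whose law is proportional to $J$. By \eqref{Jslab}, $\EE h(Y)\asymp1/t$, and $h(Y)\ge c/t$ with probability at least $1/2$. Apply the Harnack inequality and \eqref{Jslab} on $\{h\le c/t\}$, with $c$ small. This gives $\sum_y\min\{J(y),J(y+e)\}\gtrsim1$ for every lattice vector $e$ with $|e|\le1$. Choosing $e$ along a coordinate axis, we obtain
\begin{equation}\label{overlap}
\EE(\theta\cdot Y)^2\gtrsim|\theta|^2,\qquad1-|\EE e^{ik\cdot Y}|\gtrsim\min\{1,|k|^2\}\quad(|k|\le\pi\xi).
\end{equation}

\subsection{Curvature of the Wulff shape}

The function $f$ describes the boundary of the Wulff shape near $\mu$. The next lemma bounds its curvature uniformly in $\beta$.

\begin{lemma}\label{lem:curv}
For $\|\theta\|_1\le1/2$, we have $f(\theta)+f(-\theta)\asymp|\theta|^2$.
\end{lemma}

\begin{proof}
Fix $\theta$ with $\|\theta\|_1=1/2$, and let $\Psi(s)=f(s\theta)+f(-s\theta)$ for $s\in[0,1]$. This function is convex, and $0\le\Psi(s)\le2s$. By \eqref{norm},
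\begin{equation}\label{cosh}
2\,\EE[\cosh(s\theta\cdot Y)-1]=\sum_\pm\EE\bigl[e^{\pm s\theta\cdot Y}(1-e^{-f(\pm s\theta)h(Y)})\bigr]+O(\omega).
\end{equation}
By \eqref{Jslab}, $\EE e^{|s\theta\cdot Y|}\lesssim1$ whenever $T\Psi(s)\le1$.

First, $\Psi(s)\ge s^5$ for all small $s$. Otherwise, \eqref{cosh} and \eqref{overlap} with $T=s^{-5/2}$ would give $s^2\lesssim s^{5/2}+s^{19/8}$.

Call $\sigma$ \emph{doubling} if $\Psi(2\sigma)\le100\,\Psi(\sigma)$. Let $\sigma$ be small and doubling. Take $T=1/\Psi(2\sigma)\ge1/(4\sigma)$ and $X=\sigma\theta\cdot Y$, so that $\EE e^{2|X|}\lesssim1$. At $s=\sigma$, the right-hand side of \eqref{cosh} is at least $c\Psi(\sigma)/t-C\omega\gtrsim T^{-\delta}$, and the left-hand side is $O((\EE X^2)^{1/2})$. Therefore $T^{-2\delta}\lesssim\EE X^2\lesssim1$. At $s=u\sigma$ with $u\le1$, we have $T\Psi(s)\le u$, and \eqref{cosh} becomes
\[
u^2\EE X^2+O(u^4)=\Psi(u\sigma)\,[\EE h(Y)+O(uT)]+O(\omega).
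\]
It follows that
\begin{equation}\label{quad}
\Psi(u\sigma)=u^2\,\frac{\EE X^2}{\EE h(Y)}\,\bigl[1+O(T^{-1/40})\bigr]\qquad(T^{-1/4}\le u\le T^{-1/20}).
\end{equation}

In particular, $\sigma'=T^{-1/10}\sigma$ is doubling, and $T'=1/\Psi(2\sigma')$ lies in $[T^{1.1},T^{1.3}]$. The intervals of $s$ on which \eqref{quad} applies for $\sigma$ and for $\sigma'$ therefore overlap. When we iterate, the relative errors are summable. So $\Psi(s)/s^2$ varies by at most a constant factor on $(0,T^{-1/20}\sigma]$.

Finally, $s^5\le\Psi(s)\le2s$ for small $s$, and $100>2^5$. So starting from a small constant, we reach a doubling $\sigma$ after a bounded number of halvings. For this $\sigma$, both $\sigma$ and $T$ are of order $1$. This gives $\Psi(s)\asymp s^2$ for $s\le c$, and hence on $[0,1]$ by monotonicity.
\end{proof}

\subsection{Local limit theorem: proof of \eqref{goal}}

Let $W_j$ be a sum of $j$ independent copies of $Y$. Let $\mathfrak n$ be the Gaussian density on $\mathbb R^d$ with the mean and covariance of $W_j$.

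\begin{lemma}\label{lem:llt}
The vector $(t\,h(Y),\sqrt t\,Y^\perp)\in\mathbb R\times\mu^\perp$ has covariance comparable to the identity, and $|\EE Y^\perp|\lesssim\sqrt{\omega/t}$. If $j\asymp T^{3/4}$, then uniformly in lattice points $y$,
\[
\PP(W_j=y)=m^d\bigl[\mathfrak n(y)+O(j^{-1/2}\max\mathfrak n)\bigr],\qquad\max\mathfrak n\asymp\frac t{\sqrt j}\Bigl(\frac tj\Bigr)^{(d-1)/2}.
\]
\end{lemma}

\begin{proof}
By \eqref{norm}, Jensen's inequality and Lemma~\ref{lem:curv}, $\EE[\theta\cdot Y]\le C(|\theta|^2/t+\omega)$. Taking $|\theta|=\sqrt{\omega t}$ bounds the mean. By \eqref{Jslab} with $|\theta|\asymp n^{-1/2}$ on $S_n$, the rescaled vector has a bounded third moment.

Let $y,y'$ be independent, with law proportional to $g$ on $S_n$, and let $\Delta=\theta\cdot(y-y')$ with $|\theta|=n^{-1/2}$. By Lemmas~\ref{lem:slab} and~\ref{lem:curv},
\[
ce^{cu^2}\le\EE e^{u\Delta}\le Ce^{Cu^2}\qquad(0\le u\le c\sqrt n).
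\]
Choose a constant $u$ with $ce^{cu^2}\ge2e^u$. The Cauchy--Schwarz inequality then gives $\PP(\Delta\ge1)\gtrsim1$ for large $n$. By \eqref{Jslab}, the same holds with $J$ in place of $g$ when $n\le n_*:=c_1/t$, for a small constant $c_1$.

Write $k=\theta+\alpha\mu$ and $\|k\|_n^2=n|\theta|^2+n^2\alpha^2$. Let $n\le n_*$ exceed a large constant. The event $\{h(Y)<n\}$ has probability of order $tn$. Let $V$ be the conditional variance of $k\cdot Y$ on this event. The variation within slabs gives $V\ge cn|\theta|^2-C\alpha^2$, and the variation of $h$ gives $V\ge cn^2\alpha^2-Cn|\theta|^2$. Hence $V\gtrsim\|k\|_n^2$. For $n=n_*$, this proves the claim about the covariance.

The conditional third moment of $k\cdot Y$ is $O(\|k\|_n^3)$. So for a small constant $c_2$, the function $\varphi(k)=\EE e^{ik\cdot Y}$ satisfies $1-|\varphi(k)|\gtrsim tn$ when $\|k\|_n=c_2$. We deduce that
\[
1-|\varphi(k)|\gtrsim t^{2/3}\qquad(\|k\|_{n_*}\ge c_2,\ |k|\le\pi\xi).
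\]
Indeed, for $|k|\ge t^{1/3}$ this follows from \eqref{overlap}. For smaller $|k|$, there is $n\in[ct^{-1/3},n_*]$ with $\|k\|_n=c_2$.

Since $J\lesssim tm^d$, Parseval's identity gives $\int_{|k|\le\pi\xi}|\varphi|^2\,dk\lesssim t$. In the formula
\[
\PP(W_j=y)=m^d(2\pi)^{-d}\int_{|k|\le\pi\xi}\varphi(k)^je^{-ik\cdot y}\,dk,
\]
the region $\|k\|_{n_*}\ge c_2$ therefore contributes $O(m^de^{-cT^{1/12}})$. On the remaining region, Taylor expansion shows that $\varphi^j$ differs from the Gaussian characteristic function by $O(j\|k\|_{n_*}^3e^{-cj\|k\|_{n_*}^2})$. Integration completes the proof.
\end{proof}

\begin{proof}[Proof of \eqref{goal}]
Let $z$ be any lattice point with $n=h(z)$ large. Choose $T$ so that $T^{3/4}/t=n$, and let $j=\lfloor n/(4\EE h(Y))\rfloor$. Then $j\asymp T^{3/4}$ and $j\omega\asymp T^{-1/5}$. Put
\[
\bar g(n)=m^{-d}\sup\{g(y):n/3\le h(y)\le n-1\}\lesssim1 .
\]
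By \eqref{ren} and \eqref{norm}, $g(y)=\EE g(y-Y)+O(\omega m^d\bar g(n))$ when $n/2\le h(y)\le n$. Iterate this $j$ times from $z$, stopping if $h(W_i)$ exceeds $n/2$. Let
\[
\mathcal E=\{y:|h(y)-j\EE h(Y)|\le T^{2\delta}\sqrt j/t\}.
\]
Hoeffding's inequality gives $\PP(W_j\notin\mathcal E)\le2e^{-2T^{2\delta}}$, and no stopping occurs if $W_j\in\mathcal E$. By Lemma~\ref{lem:slab}, $g(z-\cdot)$ has mass $O(T^{2\delta}\sqrt j/t)$ on $\mathcal E$. Lemma~\ref{lem:llt} now gives
\begin{equation}\label{final}
m^{-d}g(z)=\sum_{y\in\mathcal E}\mathfrak n(y)g(z-y)+O\bigl(T^{-1/5}[\bar g(n)+n^{-(d-1)/2}]\bigr).
\end{equation}

We have $\mathfrak n(y)\le(\max\mathfrak n)\exp\{-ct^2(h(y)-j\EE h(Y))^2/j\}$. Summing slab by slab shows that the main term of \eqref{final} is $O(n^{-(d-1)/2})$. Since $T\to\infty$ with $n$, induction on $\lfloor n\rfloor$ gives $g(z)\lesssim m^dh(z)^{-(d-1)/2}$ for all $z$ with $h(z)\ge n_0$. This is the upper bound. It also shows that the error in \eqref{final} is $O(T^{-1/5}n^{-(d-1)/2})$.

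For the lower bound, take $z=x$, so that $z^\perp=0$. Restrict the sum in \eqref{final} to
\[
|h(y)-j\EE h(Y)|\le\sqrt j/t,\qquad|y^\perp|\le C_2\sqrt n .
\]
If $C_2$ is large, then by Lemmas~\ref{lem:slab} and~\ref{lem:curv} and Chernoff's bound, $g(z-\cdot)$ has mass of order $\sqrt j/t$ on this set. Also $|\EE W_j^\perp|\lesssim\sqrt{j\omega\,n}$, so $\mathfrak n\gtrsim\max\mathfrak n$ there. The main term is therefore at least $cn^{-(d-1)/2}$. This proves \eqref{goal} and completes the proof of Theorem~\ref{thm:main}.
\end{proof}

\end{document}
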